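\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\artanh}{artanh}

\title{A criterion on the Bethe free energy for rapid mixing of ferromagnets on graphs of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
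For two classes of ferromagnets, we show that uniqueness of the critical point of the Bethe free energy, or equivalently uniqueness on the $\Delta$-regular tree, implies polynomial mixing of the Glauber dynamics on every graph of maximum degree $\Delta$.
For the Ising model in a nonzero uniform field, this holds at all temperatures and for all $\Delta\geq 3$.
For the $q$-state Potts model, it holds for all but finitely many pairs $(q,\Delta)$, in particular whenever $q\geq 2000$.
Both thresholds are sharp.
The proof splits the Gibbs measure into a renormalised measure and a product measure, and rests on a version of the tree recursion that remains valid on graphs with cycles.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a graph with $n\geq 2$ vertices and maximum degree at most $\Delta\geq 3$, and set $d=\Delta-1$.
Given a finite set $\Sigma$, a symmetric function $W:\Sigma^2\to(0,\infty)$ and a weight $\alpha:\Sigma\to(0,\infty)$, consider the Gibbs measure
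\begin{equation}
\mu(\sigma)\propto\prod_{xy\in E}W(\sigma_x,\sigma_y)\prod_{x\in V}\alpha(\sigma_x),\qquad \sigma\in\Sigma^V .
\end{equation}
In the Glauber dynamics, each spin is resampled at rate one from its conditional law given the others.
The spectral gap $\gamma(\mu)$ is the largest $\gamma$ such that, for every $f:\Sigma^V\to\R$,
\begin{equation}\label{eq:gap}
\gamma\var_\mu(f)\leq \cE_\mu(f):=\sum_{x}\E_\mu\big[\var_\mu\big(f\mid(\sigma_y)_{y\neq x}\big)\big].
\end{equation}
Since $\log(1/\min\mu)=O(n)$, the mixing time and the inverse log-Sobolev constant are polynomial in $n$ if and only if $1/\gamma(\mu)$ is. One then speaks of rapid mixing.

The counterpart at finite degree of the mean-field free energy is the Bethe free energy. For a symmetric probability measure $\rho$ on $\Sigma^2$ with marginal $\rho_1$, it is
\begin{equation}
\cF(\rho)=\frac{\Delta}{2}\sum_{\Sigma^2}\rho\log\frac{\rho}{W}-d\sum_{\Sigma}\rho_1\log\rho_1-\sum_\Sigma\rho_1\log\alpha .
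\end{equation}
Its critical points correspond to the fixed points of the recursion on the $\Delta$-regular tree, see e.g.~\cite{GSVY}.
For the ferromagnets studied below, a second local minimum of $\cF$ produces a metastable state on random regular graphs, and hence exponentially slow mixing~\cite{COGG,KPPY}.
We are concerned with the converse: if $\cF$ has a single critical point, is mixing rapid on \emph{every} graph of maximum degree $\Delta$?

\medskip

For general spin systems the tree need not be the worst graph~\cite{Sly}.
The answer is positive for the hard-core model, see~\cite{Weitz,CLV} and references therein, and for the Ising model without field by the work of Mossel and Sly~\cite{MS}.
These proofs use correlation bounds that survive when arbitrary spins are pinned.
For the ferromagnetic Ising model in a field and for the ferromagnetic Potts model, such bounds fail in part of the uniqueness region, see Remarks~\ref{rk:ising} and~\ref{rk:potts}.
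For the Potts model, the known conditions on general graphs~\cite{BGP,BCCPSV} stop short of the uniqueness threshold.
Blanca, Gheissari, Park and Zhang~\cite{BGPZ} recently reached this threshold on random regular graphs, building on~\cite{BG}, and they record the case of general graphs as open for $q\geq3$.

Our proof resembles in outline the strategy by which Bauerschmidt, Bodineau and Dagallier~\cite{BBD}, following~\cite{BB}, derive log-Sobolev inequalities for mean-field particle systems from a condition on the free energy.
An auxiliary variable is introduced, given which the spins are independent. Its law, the renormalised measure, is controlled through the free energy. Gradients in the auxiliary variable are covariances under the conditional law, the fluctuation measure, and atypical values of the auxiliary variable are treated separately.
In~\cite{BBD} the auxiliary variable is a Gaussian field coupled to the macroscopic modes.
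A graph of bounded degree has no such distinguished modes, and we use the Edwards--Sokal bonds~\cite{ES} instead.
The atypical values are then bond configurations with a large cluster. To handle them we adopt the idea of~\cite{BGPZ} that a density with small Dirichlet form should give little weight to large clusters.

In~\cite{BGPZ} this last property is derived from the tree-like geometry of the graph, or from polynomial volume growth.
Our main new ingredient, Proposition~\ref{prop:recursion}, needs neither.
It shows that cycles can only lower a positive magnetisation, so that the tree recursion is an upper bound on any graph until the magnetisation changes sign. From that point on the degree no longer matters, and a whole cluster can be treated as one spin.

\subsection{Ising model in an external field}

Let $J>0$. We take the field to favour the minus spin and allow it to depend on the vertex:
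\begin{equation}\label{eq:ising}
\mu(\sigma)\propto\exp\Big[J\sum_{xy\in E}\sigma_x\sigma_y-\sum_{x\in V}h_x\sigma_x\Big],\qquad\sigma\in\{-1,1\}^V .
\end{equation}
For a constant field $h>0$, the tree recursion is $H\mapsto d\,g(H)-h$ with $g(H)=\artanh(\tanh J\tanh H)$.
It has a single fixed point if and only if
\begin{equation}\label{eq:hu}
h>h_u(J,\Delta):=\max_{H\geq0}\big\{d\,g(H)-H\big\}.
\end{equation}

\begin{theorem}[Ising model]\label{thm:ising}
Let $\Delta\geq3$, $J>0$ and $\bar h\geq h>h_u(J,\Delta)$.
There is $C=C(\Delta,J,h,\bar h)$ such that, for every graph of maximum degree at most $\Delta$ and all fields $h_x\in[h,\bar h]$, the measure~\eqref{eq:ising} satisfies $\gamma(\mu)\geq n^{-C}$.
\end{theorem}

The proof also has the following static consequence.

\begin{corollary}\label{cor:uniq}
For a constant field $h>h_u(J,\Delta)$, the Ising model has a unique Gibbs measure on every infinite graph of maximum degree at most $\Delta$.
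\end{corollary}

\begin{remark}\label{rk:ising}
(i) One has $h_u>0$ exactly when $d\tanh J>1$. The case $d\tanh J<1$ is covered by~\cite{MS}, and sufficiently strong fields by~\cite{CLV}. For $|h|<h_u$, random regular graphs have metastable states~\cite{KPPY}, so the threshold is sharp.

(ii) Theorem~\ref{thm:ising} does not survive pinning. Let $\Delta\geq4$ and $2\tanh J>1$. Since $g<J$, we have $h_u(J,\Delta)<h_u(J,3)+(\Delta-3)J$. We can therefore choose $h>h_u(J,\Delta)$ with $0<h-(\Delta-3)J<h_u(J,3)$. Attach $\Delta-3$ leaves to each vertex of a random cubic graph and pin them to $+1$. The pinned system is metastable by~(i).
\end{remark}

\subsection{Potts model}

For an integer $q\geq3$ and $\beta>0$, the Potts measure is
\begin{equation}\label{eq:potts}
\mu(\sigma)\propto\exp\Big[\beta\sum_{xy\in E}\one_{\sigma_x=\sigma_y}\Big],\qquad \sigma\in\{1,\dots,q\}^V .
\end{equation}
Uniqueness on the tree holds for $\beta<\beta_u(q,\Delta)$, where (see~\cite{Hag,GSVY,BGPZ})
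\begin{equation}\label{eq:betau}
e^{\beta_u(q,\Delta)}=1+\inf_{y>1}\frac{(y-1)(y^{d}+q-1)}{y^{d}-y}.
\end{equation}

\begin{theorem}[Potts model]\label{thm:potts}
There is an absolute constant $\Delta_0$ with the following property. Let $q,\Delta\geq3$ with $q\geq2000$ or $\Delta\geq\Delta_0$, and let $0<\beta<\beta_u(q,\Delta)$.
There is $C=C(\Delta,q,\beta)$ such that, for every graph of maximum degree at most $\Delta$, the measure~\eqref{eq:potts} satisfies $\gamma(\mu)\geq n^{-C}$.
The same bound holds for the spectral gaps of the Swendsen--Wang dynamics and of the random-cluster Glauber dynamics.
\end{theorem}

\begin{remark}\label{rk:potts}
For each admissible pair $(q,\Delta)$ the theorem covers the whole interval $(0,\beta_u)$. Above $\beta_u$ the Glauber dynamics is exponentially slow on random regular graphs~\cite{COGG}.
The admissible pairs include $(7735,4)$, for which spectral independence is shown to fail below $\beta_u$ in~\cite{BGPZ}.
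\end{remark}

\subsection{Possible generalisations}

Two questions are not answered here.
\begin{enumerate}
\item Theorem~\ref{thm:potts} leaves out finitely many pairs $(q,\Delta)$, and we have not computed $\Delta_0$. The restriction enters only through the equilibrium estimate of Proposition~\ref{prop:tails}.
\item Our exponents $C$ are large and grow near the thresholds. On random regular graphs, \cite{BGPZ} obtains the much better bound of $n\,\mathrm{polylog}(n)$ updates. Do $O(n\log n)$ updates suffice on all graphs?
\end{enumerate}

In what follows, $c,C>0$ may change from line to line and depend only on the parameters listed in the theorems. The letter $L$ denotes an integer at least $2$. We often use that a vertex belongs to at most $e^{CL}$ connected subgraphs with at most $L$ vertices. Two general lemmas on Glauber dynamics are proved in Appendix~\ref{app}.

\section{Ising model in an external field}\label{sec:ising}

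This section contains the proofs of Theorem~\ref{thm:ising} and Corollary~\ref{cor:uniq}. We fix $h>h_u(J,\Delta)$ and set $a=h/\Delta$.

\subsection{Measure decomposition}

Sample $\sigma$ from $\mu$, and open each edge whose endpoints agree independently with probability $1-e^{-2J}$. Let $\omega\subset E$ be the set of open edges, let $\PP$ be the law of $(\sigma,\omega)$, and let $\cC_x$ be the vertex set of the cluster of $x$ in $\omega$. Then
\begin{equation}\label{eq:decomp}
\E_\mu[f]=\E_\phi\big[\E_{\mu^\omega}[f]\big],
\end{equation}
where the \emph{renormalised measure} $\phi$ is the law of $\omega$ and the \emph{fluctuation measure} $\mu^\omega$ is the law of $\sigma$ given $\omega$.
Under $\mu^\omega$ the clusters carry independent spins, and a cluster $K$ has spin $+1$ with probability $(1+\exp[2\sum_{x\in K}h_x])^{-1}$.

The quantity $\E_\phi[\var_{\mu^\omega}(f)]$ is the Dirichlet form of the Swendsen--Wang dynamics.
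Feng, Guo and Wang~\cite{FGW} proved that, for fixed $J>0$ and fields of constant sign, this dynamics has polynomial mixing time on every graph. In terms of the spectral gap their result reads as follows.

\begin{lemma}[\cite{FGW}]\label{lem:FGW}
For every $f$, one has $\var_\mu(f)\leq n^C\,\E_\phi[\var_{\mu^\omega}(f)]$.
\end{lemma}

It thus remains to compare cluster flips with single spin flips. The difficulty comes from large plus clusters, and this is where the condition~\eqref{eq:hu} is used.

\subsection{The tree recursion on a general graph}

For a ferromagnetic Ising measure with arbitrary fields, in which some spins may be pinned to $+1$, write $M(x)=\artanh\langle\sigma_x\rangle\in(-\infty,\infty]$. We set $g(\infty)=J$.
The next inequality is in the spirit of the Bethe upper bound on the magnetisation in a positive field, due to Krinsky~\cite{Krinsky}; see also~\cite{CDKP}.

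\begin{lemma}\label{lem:edge}
Let $x\neq y$, with $x$ not pinned. If the measure is tilted by $e^{J\sigma_x\sigma_y}$, then the new value of $M(x)$ is at most $\big(M(x)+g(M(y))\big)_+$.
\end{lemma}

\begin{proof}
With $t=\tanh J$, the new magnetisation at $x$ is
\[
\frac{\langle\sigma_x\rangle+t\langle\sigma_y\rangle}{1+t\langle\sigma_x\sigma_y\rangle}.
\]
If the numerator is not positive, there is nothing to prove. Otherwise the FKG inequality $\langle\sigma_x\sigma_y\rangle\geq\langle\sigma_x\rangle\langle\sigma_y\rangle$ and the addition formula for $\tanh$ bound the ratio by $\tanh(M(x)+g(M(y)))$.
\end{proof}

\begin{proposition}\label{prop:recursion}
There is an integer $R=R(\Delta,J,h)$ with the following property.
Consider a finite multigraph without loops and a set $D$ of vertices, such that all vertices at distance between $1$ and $R$ from $D$ have degree at most $\Delta$.
Consider the Ising measure on this multigraph with fields $h_x\geq a\deg(x)$ and with arbitrary fixed spins on $D$.
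Then, for every vertex $z$ at distance more than $R$ from $D$,
\begin{equation}
M(z)\leq-\big(h_z-a\deg(z)\big).
\end{equation}
\end{proposition}

Note that the degree of $z$ is not restricted.

\begin{proof}
Define
\[
H_0=\infty,\qquad H_{k+1}=\max\{d\,g(H_k)-h,\,-a\},\qquad b_k=\big(g(H_k)-a\big)_+ .
\]
Both sequences are nonincreasing, and $d\,b_k-a=H_{k+1}$ because $h=(d+1)a$.
By~\eqref{eq:hu}, if $0\leq H_k<\infty$ then $H_{k+1}\leq\max\{H_k-(h-h_u),-a\}$.
Hence there is $R$ with $H_R\leq0$, and $b_k=0$ for all $k\geq R$.

By monotonicity we may pin all spins of $D$ to $+1$. Let $k(x)$ be the minimum of $R+1$ and the distance from $x$ to $D$.
We build the graph edge by edge, each edge bringing along its share of the field.
For a set $F$ of edges, let $M_F$ refer to the Ising measure with edge set $F$ and fields $a\deg_F(x)$. We claim that
\begin{equation}\label{eq:claim}
M_F(x)\leq\sum_{xy\in F}b_{k(y)},\qquad x\notin D,
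\end{equation}
where the sum is over the edges of $F$ at $x$.

We use induction on $|F|$. If no edge of $F$ contains $x$, then $M_F(x)=0$. Otherwise, remove such an edge $xy$ and call the remaining set $F'$. We first check that
\begin{equation}\label{eq:cavity}
M_{F'}(y)-a\leq H_{k(y)}.
\end{equation}
This is trivial if $k(y)=0$. If $1\leq k(y)\leq R$, then $y$ has at most $d$ edges in $F'$, and the induction hypothesis gives $M_{F'}(y)\leq d\,b_{k(y)-1}$. If $k(y)=R+1$, the same bound holds whatever the degree, as all terms in~\eqref{eq:claim} vanish. This proves~\eqref{eq:cavity}.

We pass from $F'$ to $F$ by three tilts. The tilt by $e^{-a\sigma_y}$ lowers $M(y)$ by $a$ and, by FKG, does not increase $M(x)$. The tilt by $e^{J\sigma_x\sigma_y}$ is controlled by Lemma~\ref{lem:edge}. The tilt by $e^{-a\sigma_x}$ lowers $M(x)$ by $a$.
If $s\geq0$ denotes the right-hand side of~\eqref{eq:claim} for $F'$, we obtain
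\[
M_F(x)\leq\big(s+g(H_{k(y)})\big)_+-a\leq s+b_{k(y)},
\]
which is~\eqref{eq:claim}.

Taking for $F$ the set of all edges gives $M_F(z)\leq0$. Raising the fields to $h_x$ at the vertices $x\neq z$ does not increase $M(z)$. Raising the field at $z$ lowers $M(z)$ by exactly $h_z-a\deg(z)$.
\end{proof}

\subsection{The fluctuation measure -- Proof of Theorem~\ref{thm:ising}}

\begin{proposition}\label{prop:plus}
For every $x\in V$, every $L$ and every function $f$ of the spins,
\begin{equation}
\E\big[f^2\,\one\{\sigma_x=1,\,|\cC_x|\geq L\}\big]\leq4e^{-4a(L-1)}\,\E_\mu[f^2]+e^{CL}\cE_\mu(f).
\end{equation}
\end{proposition}

\begin{proof}
Explore the cluster of $x$ by examining, one at a time and in a fixed order, the edges that leave the set of vertices reached so far. Stop as soon as this set has $L$ vertices.
The event $\{|\cC_x|\geq L\}$ is thereby split into at most $2^{\Delta L}$ disjoint events $A$. Each of them prescribes the state of the examined edges and determines a connected set $K\ni x$ of $L$ vertices.

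Fix $A$, and let $\Lambda$ be the set of vertices within distance $R$ of $K$, so that $|\Lambda|\leq CL$.
Given $A$ and the spins outside $\Lambda$, the spins form an Ising model on a multigraph. It is obtained from $G$ by deleting the examined closed edges and contracting $K$ to a vertex $z$.
This vertex has field $h_z\geq a\Delta L$ and degree at most $\Delta L-2(L-1)$. Proposition~\ref{prop:recursion} with $D=V\setminus\Lambda$ gives $M(z)\leq-2a(L-1)$, and so
\begin{equation}\label{eq:local}
\PP\big[\sigma_x=1\mid A,\,\sigma_{V\setminus\Lambda}\big]\leq\vartheta:=e^{-4a(L-1)}.
\end{equation}

Let $\bar f=\E_\mu[f\mid\sigma_{V\setminus\Lambda}]$ and $r=\E_\mu[(f-\bar f)^2]$. By Lemma~\ref{lem:osc}, $r\leq e^{CL}\cE_\mu(f)$. By~\eqref{eq:local},
\[
\E[f^2\one_A\one_{\sigma_x=1}]\leq2\,\E[\bar f^2\one_A\one_{\sigma_x=1}]+2r\leq2\vartheta\,\E[\bar f^2\one_A]+2r\leq4\vartheta\,\E[f^2\one_A]+6r .
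\]
Summing over $A$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ising}]
Let $\E_\mu[f]=0$ and $\E_\mu[f^2]=1$. Since $\mu^\omega$ is a product measure,
\begin{equation}\label{eq:tensor}
\var_{\mu^\omega}(f)\leq\sum_K\E_{\mu^\omega}[\var_K(f)],
\end{equation}
where the sum is over the clusters of $\omega$ and $\var_K$ is the variance in the spin of $K$.
By Lemma~\ref{lem:osc}, applied to each connected set, the clusters with $|K|<L$ contribute at most $ne^{CL}\cE_\mu(f)$ in expectation.

Let now $|K|\geq L$. Write $\pi_\pm$ for the probabilities of the two spins of $K$ and $f_\pm$ for the corresponding values of $f$. As $\pi_+\leq e^{-2hL}$,
\[
\var_K(f)=\pi_+\pi_-(f_+-f_-)^2\leq2\pi_+f_+^2+2e^{-2hL}\pi_-f_-^2 .
\]
The large clusters therefore contribute at most
\[
2\sum_{x\in V}\E\big[f^2\,\one\{\sigma_x=1,\,|\cC_x|\geq L\}\big]+2ne^{-2hL}.
\]
Lemma~\ref{lem:FGW} and Proposition~\ref{prop:plus} now give
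\[
1\leq n^C\big(e^{-cL}+e^{CL}\cE_\mu(f)\big).
\]
Choose $L$ of order $\log n$ such that $n^Ce^{-cL}\leq1/2$. Then $\cE_\mu(f)$ is bounded below by a negative power of $n$.
\end{proof}

\subsection{Uniqueness -- Proof of Corollary~\ref{cor:uniq}}

Fix a vertex $x$. Let $m^\pm$ be its magnetisation in the plus and minus states. It suffices to show that $m^+\leq m^-$. Let $\Lambda_N$ be the ball of radius $N$ around $x$, and $m_N$ the magnetisation of $x$ in $\Lambda_N$ with free boundary condition.

Consider the plus boundary condition outside $\Lambda_{N'}$. By~\eqref{eq:local}, the probability that an open path joins $\Lambda_N$ to the boundary tends to $0$ as $N'\to\infty$. If there is no such path, then given the clusters of the boundary, the other spins form a free Ising model on a graph containing $\Lambda_N$. The Griffiths inequality gives $m^+\leq m_N$.

By the GHS inequality, $-m_N$ is concave along every nonnegative direction in the fields. In particular $h\sum_{y}\cov(\sigma_x,\sigma_y)\leq1$ in $\Lambda_N$. Hence, for some $1\leq r\leq N$, the sum of these covariances over the sphere of radius $r$ is at most $1/(hN)$.
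The minus boundary condition outside $\Lambda_r$ acts as an extra field of at most $J\Delta$ on this sphere. The Griffiths inequality and concavity give $-m^-\leq-m_N+J\Delta/(hN)$. Letting $N\to\infty$ concludes the proof.\qed

\section{Potts model -- Proof of Theorem~\ref{thm:potts}}\label{sec:potts}

In this section $q,\Delta,\beta$ are as in Theorem~\ref{thm:potts}, and $E\neq\emptyset$. We set $B=e^\beta$, $v=B-1$ and $p=1-e^{-\beta}$. No analogue of Lemma~\ref{lem:FGW} is available, so the renormalised measure has to be studied as well.

\subsection{Measure decomposition}

Let $\PP(\sigma,\omega)\propto v^{|\omega|}\one\{\sigma\text{ is constant on the clusters of }\omega\}$. The decomposition~\eqref{eq:decomp} holds again. The fluctuation measure $\mu^\omega$ gives independent uniform colours to the clusters. The renormalised measure is $\phi=\phi_0$, where
\begin{equation}
\phi_\epsilon(\omega)\propto v^{|\omega|}\prod_{K\text{ cluster of }\omega}\big(q-1+e^{\epsilon|K|}\big),\qquad\epsilon\geq0 .
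\end{equation}
For $e\notin\omega$, the ratio $\phi_\epsilon(\omega\cup e)/\phi_\epsilon(\omega)$ equals $v$ if the endpoints of $e$ are in the same cluster. If they are in distinct clusters of sizes $k$ and $l$, it equals
\begin{equation}\label{eq:odds}
v\,\frac{1+(q-1)\theta_k\theta_l}{q},\qquad\theta_k=\frac{e^{\epsilon k}-1}{e^{\epsilon k}+q-1}\in[0,1).
\end{equation}
This ratio increases with $\omega$, so $\phi_\epsilon$ is monotone in the sense of Appendix~\ref{app}.
The two measures in the decomposition are controlled by the next propositions, proved in Sections~\ref{sec:ren} and~\ref{sec:fluct}.

\begin{proposition}\label{prop:ren}
There is $\epsilon_0=\epsilon_0(\Delta,q,\beta)>0$ such that, for $\epsilon\in[0,\epsilon_0]$, all $x\in V$ and all $L$,
\[
\phi_\epsilon\big[|\cC_x|\geq L\big]\leq Ce^{-cL},\qquad\gamma(\phi_\epsilon)\geq n^{-C}.
\]
\end{proposition}

\begin{proposition}\label{prop:fluct}
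If $\E_\mu[f^2]=1$ and $\cE_\mu(f)\leq1$, then for all $L$,
\[
\E_\phi\big[\var_{\mu^\omega}(f)\big]\leq n^C\Big(e^{-cL}+e^{CL}\sqrt{\cE_\mu(f)}\Big).
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:potts}]
With $F(\omega)=\E_{\mu^\omega}[f]$, the variance splits as
\[
\var_\mu(f)=\E_\phi\big[\var_{\mu^\omega}(f)\big]+\var_\phi(F).
\]
As in~\cite{BBD}, the gradient of $F$ is a covariance under the fluctuation measure. Indeed, for $e=xy\notin\omega$, the measure $\mu^{\omega\cup e}$ is $\mu^\omega$ conditioned on $\sigma_x=\sigma_y$, an event of probability at least $1/q$. Thus
\[
\big(F(\omega\cup e)-F(\omega)\big)^2=\frac{\cov_{\mu^\omega}(f,\one_{\sigma_x=\sigma_y})^2}{\mu^\omega[\sigma_x=\sigma_y]^2}\leq q\var_{\mu^\omega}(f).
\]
Consequently $\cE_\phi(F)\leq q|E|\,\E_\phi[\var_{\mu^\omega}(f)]$, and Proposition~\ref{prop:ren} gives
\begin{equation}\label{eq:SW}
\var_\mu(f)\leq n^C\,\E_\phi\big[\var_{\mu^\omega}(f)\big].
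\end{equation}
This is the claim for the Swendsen--Wang dynamics, by a form of Ullrich's comparison~\cite{Ullrich}. The claim for the random-cluster dynamics is Proposition~\ref{prop:ren} with $\epsilon=0$.

Finally, let $f$ have mean $0$ and variance $1$. If $\cE_\mu(f)\leq1$, then~\eqref{eq:SW} and Proposition~\ref{prop:fluct}, with $L$ a large multiple of $\log n$, give $\cE_\mu(f)\geq n^{-C}$.
\end{proof}

\subsection{Comparison with an Ising model}

For $S\subset V$, let $e(S)$ be the number of edges inside $S$, and $\partial(S)$ the number of edges with exactly one endpoint in $S$. With $B'=1+v/(q-1)$, define
\begin{equation}\label{eq:lambda}
\lambda_\epsilon(S)\propto e^{\epsilon|S|}\,(q-1)^{|V\setminus S|}\,B^{e(S)}\,(B')^{e(V\setminus S)} .
\end{equation}
For $\epsilon=0$ this is the rank two approximation of Bencs, Borb\'enyi and Csikv\'ari~\cite{BBC}, in which $S$ plays the role of one colour class.
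Assigning the spin $+1$ to $S$ turns $\lambda_\epsilon$ into the Ising measure~\eqref{eq:ising} with
\[
J=\tfrac14\log(BB'),\qquad h_x=\tfrac12\log(q-1)-\kappa\deg(x)-\tfrac\epsilon2,\qquad\kappa=\tfrac14\log(B/B')>0 .
\]
In particular $h_x\geq h-\epsilon/2$, where $h:=\frac12\log(q-1)-\kappa\Delta$.

\begin{lemma}\label{lem:match}
If $\beta<\beta_u(q,\Delta)$, then $h>h_u(J,\Delta)$.
\end{lemma}

\begin{proof}
Set $X=(q-1)e^{2(H-\kappa)}$. Then $e^{2g(H)}=e^{-2\kappa}(BX+q-1)/(X+v+q-1)$, so the map $H\mapsto d\,g(H)-h$ becomes
\[
X\mapsto\Big(\frac{BX+q-1}{X+v+q-1}\Big)^d .
\]
If $H\geq0$, then $X>1$ because $B/B'<q-1$. With $y=X^{1/d}$, the image of $X$ is smaller than $X$ if and only if $v(X-y)<(y-1)(X+q-1)$, which holds by~\eqref{eq:betau}. Hence $d\,g(H)-H<h$ for all $H\geq0$.
\end{proof}

For a connected set $K\subset V$, let $\chi(K)$ be the probability that bond percolation with parameter $p$ on the induced graph $G[K]$ is connected, and set
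\begin{equation}\label{eq:U}
U(K)=\chi(K)\,q^{-|K|}\exp\Big[\beta\Big(1-\frac1q\Big)e(K)-\frac\beta q\,\partial(K)\Big].
\end{equation}
The following estimate is proved in Section~\ref{sec:tails}.

\begin{proposition}\label{prop:tails}
Under the assumptions of Theorem~\ref{thm:potts}, there is $c_1=c_1(\Delta,q,\beta)>0$ such that
\[
\sum_{K\ni x,\,|K|=k}U(K)\leq e^{-c_1k},\qquad x\in V,\ k\geq1.
\]
\end{proposition}

We fix $\epsilon_0=\min\{c_1/2,\,h-h_u(J,\Delta)\}$ and assume from now on that $\epsilon\in[0,\epsilon_0]$. By Lemma~\ref{lem:match} and Theorem~\ref{thm:ising},
\begin{equation}\label{eq:gaplambda}
\gamma(\lambda_\epsilon)\geq n^{-C}.
\end{equation}
Let $u_{x,L}(S)$ be the probability that $x$ belongs to a cluster of at least $L$ vertices in bond percolation with parameter $p$ on $G[S]$. It vanishes if $x\notin S$, and it increases with $S$.

\begin{lemma}\label{lem:lambdatail}
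One has $\E_{\lambda_\epsilon}[u_{x,L}]\leq Ce^{-cL}$.
\end{lemma}

\begin{proof}
Let $Z(V')$ be the sum of the weights~\eqref{eq:lambda} for the graph $G[V']$. The cluster of $x$ equals $K$ when $K\subset S$, the percolation on $G[K]$ is connected, and the edges from $K$ to $S\setminus K$ are closed. The last condition cancels the weights $B$ of these edges. The event therefore has probability
\[
e^{\epsilon|K|}\,\chi(K)\,B^{e(K)}\,Z(V\setminus K)/Z(V).
\]
To bound $Z(V)$ from below, fix $S\setminus K$ and put each vertex of $K$ in $S$ independently with probability $1/q$. Consider an edge with an endpoint in $K$, and condition on its other endpoint. The mean of its logarithmic weight is then $\beta/q$ or $\frac{q-1}q\log B'$, and the latter is at least $\beta/q$. By Jensen's inequality,
\[
Z(V)\geq Z(V\setminus K)\,q^{|K|}\,e^{\beta(e(K)+\partial(K))/q}.
\]
The probability above is thus at most $e^{\epsilon|K|}U(K)$, and Proposition~\ref{prop:tails} applies.
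\end{proof}

\subsection{The renormalised measure}\label{sec:ren}

We first transfer the tail bound to every density with a small Dirichlet form.

\begin{lemma}\label{lem:FKtail}
Let $f$ be a function of $\omega$ with $\E_{\phi_\epsilon}[f^2]=1$ and $\cE:=\cE_{\phi_\epsilon}(f)\leq1$. Then
\[
\E_{\phi_\epsilon}\big[f^2\,\one\{|\cC_x|\geq L\}\big]\leq Ce^{-cL}+n^C\sqrt\cE .
\]
\end{lemma}

\begin{proof}
Sample $\omega$ from $\phi_\epsilon$. Put each cluster $K$ in a set $S$ independently, with probability $e^{\epsilon|K|}/(q-1+e^{\epsilon|K|})\geq1/q$. The joint law is
\[
P(\omega,S)\propto v^{|\omega|}\,e^{\epsilon|S|}\,(q-1)^{k(\omega,V\setminus S)}\,\one\{\text{no edge of $\omega$ joins $S$ to $V\setminus S$}\},
\]
where $k(\omega,V\setminus S)$ is the number of clusters in $V\setminus S$. The quantity to be estimated is at most $q\,\E_P[f^2\one\{x\in S,\,|\cC_x|\geq L\}]$.

Given $S$ and the edges not inside $S$, the edges inside $S$ are independent and open with probability $p$. Let $\bar f$ be the corresponding conditional mean of $f$. Tensorisation of the variance gives $\E_P[(f-\bar f)^2]\leq C\cE$, so $\E_P|f^2-\bar f^2|\leq C\sqrt\cE$. Replacing $f$ by $\bar f$ and then back, we find
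\begin{equation}\label{eq:nu}
\E_P\big[f^2\one\{x\in S,\,|\cC_x|\geq L\}\big]\leq\E_\nu[u_{x,L}]+C\sqrt\cE,\qquad\nu(S):=\sum_\omega f(\omega)^2P(\omega,S).
\end{equation}

We compare $\nu$ with $\lambda_\epsilon$ using Lemma~\ref{lem:holley}. For $y\in V$, let $f_y(\omega)$ be the value of $f$ after all edges at $y$ are closed, and define $\nu_y$ like $\nu$ with $f_y$ in place of $f$. By Lemma~\ref{lem:osc},
\begin{equation}\label{eq:nuy}
\sum_S|\nu(S)-\nu_y(S)|\leq C\sqrt\cE .
\end{equation}
Let $S\not\ni y$, and suppose that $y$ has $j$ neighbours in $S$ and $l$ neighbours outside $S$. Fix the edges not containing $y$, which determines $f_y$, and sum the weight in $P$ over the edges at $y$.
For the set $S\cup y$ this produces a factor $e^\epsilon B^j$. For the set $S$ it produces a factor of at least $(q-1)(B')^l$, since each open edge removes at most one cluster. Hence
\[
\nu_y(S\cup y)\leq\frac{e^\epsilon B^j}{(q-1)(B')^l}\,\nu_y(S)=\frac{\lambda_\epsilon(S\cup y)}{\lambda_\epsilon(S)}\,\nu_y(S).
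\]
Together with~\eqref{eq:nuy}, this bounds the defect~\eqref{eq:defect} by $\delta(\nu\,|\,\lambda_\epsilon)\leq Cn\sqrt\cE$. By Lemma~\ref{lem:holley} and~\eqref{eq:gaplambda},
\[
\E_\nu[u_{x,L}]\leq\E_{\lambda_\epsilon}[u_{x,L}]+n^C\sqrt\cE .
\]
We conclude with~\eqref{eq:nu} and Lemma~\ref{lem:lambdatail}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ren}]
The tail bound is Lemma~\ref{lem:FKtail} with $f=1$.

Write $\gamma=\gamma(\phi_\epsilon)$. Testing~\eqref{eq:gap} on a function of one edge shows that $\gamma\leq1$.
There is an increasing eigenfunction $\psi$ with eigenvalue $\gamma$, as observed by Nacu~\cite{Nacu} for the Ising model. Indeed, increasing functions span all functions, so one of them, say $F$, has a nonzero projection $\psi$ on the eigenspace. The semigroup $P_t$ preserves monotonicity, and $\psi=\lim_{t\to\infty}e^{\gamma t}(P_tF-\E_{\phi_\epsilon}[F])$.

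Let $f_\pm$ be the positive and negative parts of $\psi$, normalised in $L^2(\phi_\epsilon)$. Since $\cE_{\phi_\epsilon}(\psi_\pm)\leq\cE_{\phi_\epsilon}(\psi_\pm,\pm\psi)=\gamma\,\E_{\phi_\epsilon}[\psi_\pm^2]$, we have $\cE_{\phi_\epsilon}(f_\pm)\leq\gamma$.
Set $\pi_\pm=f_\pm^2\phi_\epsilon$. The function $f_+^2$ is increasing and $f_-^2$ is decreasing, so $\pi_+$ stochastically dominates $\pi_-$ by FKG. Their supports are disjoint, so the two configurations in a monotone coupling always differ. Therefore
\begin{equation}\label{eq:one}
\sum_{e\in E}\big(\pi_+[e\in\omega]-\pi_-[e\in\omega]\big)\geq1 .
\end{equation}

We now bound each term from above. Fix an edge $e$ and an endpoint $x$ of $e$. Let $(K,A)$ be a connected subgraph with $x\in K$ and $|K|<L$. Let $O_{K,A}$ be the event that the cluster of $x$ has vertex set $K$ and edge set $A$, and let $I_K$ be the event that all edges meeting $K$ are closed.
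The map $\omega\mapsto\omega\setminus A$ is a bijection from $O_{K,A}$ to $I_K$, and $\phi_\epsilon(\omega)=w_{K,A}\,\phi_\epsilon(\omega\setminus A)$ with a constant $w_{K,A}>0$ that does not depend on $\omega$. By Lemma~\ref{lem:osc},
\[
\big|\pi_\pm[O_{K,A}]-w_{K,A}\,\pi_\pm[I_K]\big|\leq\E_{\phi_\epsilon}\big|f_\pm(\omega)^2-f_\pm(\omega\setminus A)^2\big|\leq e^{CL}\sqrt\gamma .
\]
The event $I_K$ is decreasing, so $\pi_+[I_K]\leq\pi_-[I_K]$. It follows that
\[
\pi_+[O_{K,A}]\leq\pi_-[O_{K,A}]+2e^{CL}\sqrt\gamma.
\]
Sum this over all such $(K,A)$ with $e\in A$, and apply Lemma~\ref{lem:FKtail} to $f_+$ for the larger clusters:
\[
\pi_+[e\in\omega]-\pi_-[e\in\omega]\leq Ce^{-cL}+\big(n^C+e^{CL}\big)\sqrt\gamma .
\]
With $L$ a large multiple of $\log n$, comparison with~\eqref{eq:one} gives $\gamma\geq n^{-C}$.
\end{proof}

\subsection{The fluctuation measure}\label{sec:fluct}

Under a tilt by a function of the spins, two large clusters may prefer the same colour. The field $\epsilon_0$ serves to absorb this effect.

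\begin{proof}[Proof of Proposition~\ref{prop:fluct}]
Write $\cE=\cE_\mu(f)$ and $\pi(\omega)=\sum_\sigma f(\sigma)^2\,\PP(\sigma,\omega)$. Let $\mathcal B$ be the increasing event that $\omega$ has a cluster with at least $L$ vertices.
Outside $\mathcal B$ we use~\eqref{eq:tensor} and Lemma~\ref{lem:osc}. On $\mathcal B$ we bound the variance by the second moment. This gives
\begin{equation}\label{eq:split}
\E_\phi\big[\var_{\mu^\omega}(f)\big]\leq ne^{CL}\cE+\pi[\mathcal B].
\end{equation}

We estimate the defect of $\pi$ with respect to $\phi_{\epsilon_0}$. For $e=xy\notin\omega$,
\[
\pi(\omega\cup e)=v\sum_\sigma f(\sigma)^2\,\one_{\sigma_x=\sigma_y}\,\PP(\sigma,\omega)\leq v\,\pi(\omega).
\]
If $x$ and $y$ are in the same cluster, there is thus no contribution to the defect.
If they are in distinct clusters with at least $L$ vertices each, the ratio~\eqref{eq:odds} is at least $v(1-2qe^{-\epsilon_0L})$. These configurations contribute at most $Ce^{-\epsilon_0L}$ for each edge.

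In the remaining case the two clusters are distinct and one of them, say $K$, has fewer than $L$ vertices. Let $\bar f$ be the average of $f$ over the colour of $K$. Then $\sum_\sigma\bar f^2(\one_{\sigma_x=\sigma_y}-1/q)\PP(\sigma,\omega)=0$, and so
\[
\pi(\omega\cup e)-\frac vq\,\pi(\omega)\leq v\sum_\sigma|f^2-\bar f^2|\,\PP(\sigma,\omega).
\]
The ratio~\eqref{eq:odds} is at least $v/q$. We sum over $\omega$ and apply Lemma~\ref{lem:osc} to each possible $K$. These configurations contribute at most $e^{CL}\sqrt\cE$ for each edge.

Altogether $\delta(\pi\,|\,\phi_{\epsilon_0})\leq Cn\,(e^{-\epsilon_0L}+e^{CL}\sqrt\cE)$. Lemma~\ref{lem:holley} and Proposition~\ref{prop:ren} give
\[
\pi[\mathcal B]\leq\phi_{\epsilon_0}[\mathcal B]+n^C\delta(\pi\,|\,\phi_{\epsilon_0})\leq n^C\big(e^{-cL}+e^{CL}\sqrt\cE\big).
\]
Inserting this in~\eqref{eq:split} concludes the proof.
\end{proof}

\section{Cluster weights -- Proof of Proposition~\ref{prop:tails}}\label{sec:tails}

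We compare $U$ with independent percolation. Retain each vertex $y$ with probability $s_y$ and each edge with probability $p$. If $d_K(y)$ is the number of neighbours of $y$ in $K$, then the cluster of $x$ equals $K\ni x$ with probability
\begin{equation}\label{eq:Q}
Q(K)=\chi(K)\prod_{y\in K}s_y\prod_{y\notin K}\big(1-s_y+s_yB^{-d_K(y)}\big).
\end{equation}
These probabilities sum to at most one. It therefore suffices to show that $U(K)\leq e^{-c_1|K|}Q(K)$ for all $K$, for one choice of $(s_y)$ or for a mixture of such choices.

We also need a bound on $\beta_u$. Choosing $y=X^{1/d}$ in~\eqref{eq:betau}, and using $1+r(y-1)\leq y^r$ for $r\geq1$, gives
\begin{equation}\label{eq:betaubound}
d\,\beta_u(q,\Delta)\leq\frac{X+q-1}{X-X^{1/d}}\,\log X,\qquad X>1 .
\end{equation}

\subsection{Large number of colours}

Let $q\geq2000$. Take $s_y=s=(1+B^{-1/2})^{-1}$, so that $1-s+s/B=B^{-1/2}$. By Jensen's inequality, $1-s+sB^{-j}\geq B^{-j/2}$ for all integers $j\geq0$. Since $2e(K)+\partial(K)\leq\Delta|K|$,
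\[
\frac{U(K)}{Q(K)}\leq\frac{B^{e(K)+\partial(K)/2}}{(qs)^{|K|}}\leq\Big(\frac{B^{\Delta/2}+B^{d/2}}{q}\Big)^{|K|}.
\]
It remains to check that $B^{\Delta/2}+B^{d/2}<q$.

If $d=2$, then $e^{\beta_u}=1+2\sqrt{q-1}\leq3\sqrt q$, and the sum is at most $5.2\,q^{3/4}+3q^{1/2}$.
If $d\geq3$, take $X=8q$ in~\eqref{eq:betaubound}. Then $X^{1/d}\leq2q^{1/3}\leq0.013\,q$, so $B^d\leq(8q)^{1.13}$ and the sum is at most $(8q)^{0.754}+(8q)^{0.565}$.
Both bounds are below $1750$ at $q=2000$, and their ratios to $q$ decrease with $q$.

\subsection{Large degree}

Fix $q\geq3$. We prove the estimate for $\Delta\geq\Delta_0(q)$. The constant $\Delta_0$ in Theorem~\ref{thm:potts} is the maximum of $\Delta_0(q)$ over $3\leq q<2000$.

\subsubsection{The mean-field critical point}

For $\rho\in(0,1/2)$, let
\[
\ell(t)=\log(1-\rho+\rho e^t),\qquad b_*(\rho)=\frac{2(1-\rho)}{1-2\rho}\log\frac{1-\rho}\rho .
\]
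Jensen's inequality and the Kearns--Saul inequality~\cite{KS,BK} state that
\begin{equation}\label{eq:KS}
\rho t\leq\ell(t)\leq\rho t+\frac{1-\rho}{2b_*(\rho)}\,t^2,\qquad t\in\R .
\end{equation}
The number $b_c=b_*(1/q)$ is the critical point of the mean-field Potts model. We claim that
\begin{equation}\label{eq:room}
\limsup_{\Delta\to\infty}\Delta\,\beta_u(q,\Delta)<b_c<q .
\end{equation}
The function $j(X)=b_c(X-1)/(X+q-1)-\log X$ vanishes at $1$, $q-1$ and $(q-1)^2$. Its derivative $qb_c/(X+q-1)^2-1/X$ has at most two zeros, and it is negative near $0$ and near $\infty$.
By Rolle's theorem, $j'(1)<0$ and $j>0$ between $q-1$ and $(q-1)^2$. The first fact is $b_c<q$. The second, inserted in~\eqref{eq:betaubound}, gives the other inequality in~\eqref{eq:room}.

We can thus fix $b<b_c$ such that $\beta\Delta\leq b$ for all large $\Delta$ and all $\beta<\beta_u$. We then fix $\rho$ slightly larger than $1/q$, so that
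\[
b_*(\rho)\geq b,\qquad c_0:=\log(q\rho)-b(\rho-1/q)>0 .
\]

\subsubsection{The auxiliary field}

For a field $t\in\R^V$, let $Q_t$ be~\eqref{eq:Q} with $s_y=\rho\,e^{t_y-\ell(t_y)}$. By~\eqref{eq:KS},
\begin{align*}
\log\frac{Q_t(K)}{\chi(K)}
&=|K|\log\rho+\sum_{y\in K}t_y+\sum_{y\notin K}\ell\big(t_y-\beta d_K(y)\big)-\sum_{y\in V}\ell(t_y)\\
&\geq|K|\log\rho-\rho\beta\,\partial(K)+(1-\rho)\Big[(\one_K,t)-\frac{|t|^2}{2b}\Big].
\end{align*}
Let $T$ be the adjacency matrix divided by $\Delta$. Its spectrum lies in $[-1,1]$. We have $\beta(e(K)+\partial(K))\leq b|K|$ and $\beta e(K)\leq\frac b2(\one_K,T\one_K)$. Comparing with~\eqref{eq:U} and completing the square,
\begin{equation}\label{eq:square}
\log\frac{U(K)}{Q_t(K)}\leq-c_0|K|+\frac{(1-\rho)b}2\Big[\big|t/b-\one_K\big|^2-\big(\one_K,(1-T)\one_K\big)\Big].
\end{equation}

The field has to be drawn from a law that does not depend on $K$. By~\eqref{eq:square}, it only needs to match $b\one_K$ on the modes of $T$ with eigenvalue away from zero. These can be read off a sparse sample of $K$, as in Maurey's empirical method or the method of graph containers.

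Let $\eta\in(0,1)$. Choose an integer $N$ with $(1-\eta^2)^{2N}\leq\eta$, so that $(1-\tau^2)^{2N}\leq1-\tau+\eta$ for all $\tau\in[-1,1]$. For $F\subset V$, set
\[
t^F=b\sqrt\Delta\;\Pi\one_F,\qquad\Pi=1-(1-T^2)^N .
\]
Since $|1-(1-\tau^2)^N|\leq N|\tau|$ on $[-1,1]$, we have $|\Pi\one_{\{y\}}|^2\leq N^2|T\one_{\{y\}}|^2\leq N^2/\Delta$ for every $y$.
Let $F$ contain each vertex of $K$ independently with probability $\Delta^{-1/2}$. Separating the mean and the variance of $t^F$ gives
\begin{align}
\E\big|t^F/b-\one_K\big|^2&\leq\big|(1-T^2)^N\one_K\big|^2+\sqrt\Delta\sum_{y\in K}|\Pi\one_{\{y\}}|^2\notag\\
&\leq\big(\one_K,(1-T)\one_K\big)+\big(\eta+N^2\Delta^{-1/2}\big)|K| .\label{eq:sample}
\end{align}

Now let $\mathbf F$ contain each vertex of $V$ independently with probability $\theta=\eta\Delta^{-2N-2}$, and let $\bar Q$ be the average of $Q_{t^{\mathbf F}}$.
The value $Q_{t^{\mathbf F}}(K)$ depends only on the vertices of $\mathbf F$ within distance $2N+1$ of $K$. This neighbourhood has at most $\Delta^{2N+2}|K|$ vertices. Hence, for every $F\subset K$,
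\[
\bar Q(K)\geq\theta^{|F|}\,e^{-2\eta|K|}\,Q_{t^F}(K).
\]
Take logarithms and average over the random subset $F$ of $K$. By~\eqref{eq:square} and~\eqref{eq:sample},
\[
\frac1{|K|}\log\frac{U(K)}{\bar Q(K)}\leq-c_0+\frac b2\Big(\eta+\frac{N^2}{\sqrt\Delta}\Big)+2\eta+\frac{\log(1/\theta)}{\sqrt\Delta}.
\]
Choosing first $\eta$ small and then $\Delta$ large, both depending only on $q$, makes the right-hand side at most $-c_0/2$. This completes the proof of Proposition~\ref{prop:tails}.\qed

\appendix

\section{Two estimates for Glauber dynamics}\label{app}

Let $m$ be a probability measure on a finite product $\Sigma^I$. Assume that changing one coordinate multiplies $m$ by a factor in $[1/C,C]$. All of $\mu$, $\phi_\epsilon$ and $\lambda_\epsilon$ have this property. Define $\cE_m$ and $\gamma(m)$ as in~\eqref{eq:gap}. For a nonempty set $\Lambda\subset I$, let
\[
\osc_\Lambda f(\xi)=\max\big\{|f(\xi)-f(\xi')|:\xi'=\xi\text{ outside }\Lambda\big\}.
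\]

\begin{lemma}\label{lem:osc}
One has $\E_m[(\osc_\Lambda f)^2]\leq e^{C|\Lambda|}\cE_m(f)$.
If moreover $\E_m[f^2]=1$ and $\cE_m(f)\leq1$, then every random variable $\tilde f$ with $|f-\tilde f|\leq\osc_\Lambda f$ satisfies
\[
\E|f^2-\tilde f^2|\leq e^{C|\Lambda|}\sqrt{\cE_m(f)}.
\]
\end{lemma}

\begin{proof}
Bound the squared maximum by a sum over $\xi'$. Pass from $\xi$ to $\xi'$ one coordinate at a time and apply the Cauchy--Schwarz inequality. Each intermediate configuration has weight at least $e^{-C|\Lambda|}m(\xi)$, and each step is used by at most $|\Sigma|^{2|\Lambda|}$ pairs $(\xi,\xi')$. This gives the first bound.
The second follows from $|f^2-\tilde f^2|\leq2|f|\osc_\Lambda f+(\osc_\Lambda f)^2$.
\end{proof}

Let now $\Sigma=\{0,1\}$, and identify configurations with subsets of $I$. We call $m$ \emph{monotone} if, for every $i$, the ratio $o_i(\xi)=m(\xi\cup i)/m(\xi)$ is increasing in $\xi\not\ni i$. In that case $m$ satisfies the FKG inequality and its Glauber semigroup preserves increasing functions, see~\cite{Grimmett}. For a probability measure $\pi$, define the \emph{defect}
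\begin{equation}\label{eq:defect}
\delta(\pi\,|\,m)=\sum_{i\in I}\sum_{\xi\not\ni i}\big(\pi(\xi\cup i)-o_i(\xi)\,\pi(\xi)\big)_+ .
\end{equation}
When the defect vanishes, the next lemma is Holley's inequality~\cite{Holley}.

\begin{lemma}\label{lem:holley}
If $m$ is monotone and $u$ is increasing with values in $[0,1]$, then
\[
\E_\pi[u]\leq\E_m[u]+\frac{C|I|}{\gamma(m)}\,\delta(\pi\,|\,m).
\]
\end{lemma}

\begin{proof}
Let $P_t=e^{t\mathcal L}$ be the Glauber semigroup and $\Psi=\int_0^\infty(P_tu-\E_m[u])\,dt$. This function is increasing and solves $-\mathcal L\Psi=u-\E_m[u]$. The bound
\[
\big|P_tu-\E_m[u]\big|\leq\min\big\{1,\,e^{-\gamma(m)t}/\sqrt{\min m}\big\}
\]
and $\min m\geq e^{-C|I|}$ give $|\Psi|\leq C|I|/\gamma(m)$. Finally,
\[
\E_\pi[u]-\E_m[u]=-\E_\pi[\mathcal L\Psi]=\sum_{i\in I}\sum_{\xi\not\ni i}\frac{\Psi(\xi\cup i)-\Psi(\xi)}{1+o_i(\xi)}\,\big(\pi(\xi\cup i)-o_i(\xi)\,\pi(\xi)\big),
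\]
and the fractions lie between $0$ and $2\max|\Psi|$.
\end{proof}

\end{document}
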